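\documentclass[12pt]{amsart}
\usepackage{amsmath}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\numberwithin{equation}{section}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\Diff}{\mathrm{Diff}}

\begin{document}

\title[bi-Lyapunov stable sets with dominated splitting]
{A generic bi-Lyapunov stable set with dominated splitting is the
whole manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be a $C^1$ generic diffeomorphism of a closed connected
manifold of any dimension. We prove that a nonempty compact set which
is Lyapunov stable for $f$ and $f^{-1}$ and has a dominated splitting
is the whole manifold. In particular $f$ is transitive or its
nonwandering set is nowhere dense, as conjectured by Abdenur, Bonatti
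and D\'{\i}az. The proof combines a selecting argument of Liao's type
with a version of Ma\~n\'e's nested discs that controls the derivative.
\end{abstract}

\maketitle

\section{Introduction}

Bonatti and D\'{\i}az \cite{BD} found, on every manifold of dimension
at least three, locally generic $C^1$ diffeomorphisms with Cantor sets
that are Lyapunov stable both in the future and in the past. So
genericity alone does not prevent a proper subset from being cut off
from the rest of the manifold in both directions of time. These Cantor
sets have no interior, no periodic point and no dominated splitting,
and each of the three features has led to a problem on generic
diffeomorphisms. Abdenur, Bonatti and D\'{\i}az \cite{ABD} conjectured
that a nonwandering set with nonempty interior forces transitivity.
Bonatti and Crovisier \cite[Problem 1]{BC} asked whether a homoclinic
class that is stable in both directions is the whole manifold. X. Wang
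\cite[Conjecture 3]{Wa}, following a suggestion of D. Yang, conjectured
that an aperiodic class that is stable in both directions has no
dominated splitting. In this paper we settle all three problems.

Let $M$ be a closed connected Riemannian manifold of dimension $d\ge2$
and let $f\in\Diff^1(M)$. A compact invariant set $H$ has a {\it
dominated splitting} if there are an invariant splitting
$T_HM=E\oplus F$ into nonzero bundles of constant dimensions and numbers
$C\ge1$, $\lambda\in(0,1)$ with
\begin{equation}\label{domi}
\|Df^n|_{E(x)}\|\cdot\|Df^{-n}|_{F(f^nx)}\|\le C\lambda^n
\quad\text{for all }n\ge1,\ x\in H.
\end{equation}
The set $H$ is {\it bi-Lyapunov stable} if for every neighborhood $U$ of
$H$ there is a neighborhood $V$ of $H$ with $f^n(V)\subset U$ for all
$n\in\mathbb Z$. A property is {\it generic} if it holds on a residual
subset of $\Diff^1(M)$.

\vskip.4cm

\noindent{\bf Main Theorem.} {\it For a generic $f\in\Diff^1(M)$, every
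nonempty bi-Lyapunov stable compact invariant set with a dominated
splitting is equal to $M$.}

\vskip.4cm

No recurrence is assumed on the set, and no uniform contraction or
expansion on the bundles. Recall that an aperiodic class is a chain
recurrence class without periodic points.

\begin{cor}\label{cor}
For a generic $f\in\Diff^1(M)$ the following hold.
\begin{enumerate}
\item Every bi-Lyapunov stable homoclinic class is equal to $M$.
\item Either $f$ is transitive, or its nonwandering set is nowhere dense.
\item No bi-Lyapunov stable aperiodic class has a dominated splitting.
\end{enumerate}
\end{cor}

Several cases were known. Items (1) and (2) are proved in \cite{ABD} for
isolated classes, and for classes having both a uniformly contracted and
a uniformly expanded bundle. The second case rests on the accessibility
theorem of Dolgopyat and Wilkinson \cite{DW}, and was extended to all
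bisaturated partially hyperbolic sets by Avila, Crovisier and Wilkinson
\cite{ACW}. For surfaces see \cite{ABCD,PoS,P}, and for diffeomorphisms
far from homoclinic tangencies see \cite{P,Y}. Potrie \cite{P} also
proved that a generic bi-Lyapunov stable homoclinic class has a dominated
splitting, and we use this to deduce (1). Wang \cite{Wa} proved that on a
generic Lyapunov stable aperiodic class one of the two bundles of a
dominated splitting is uniform.

Our starting point is the proof by P. Zhang \cite{Z} that a diffeomorphism
with a global dominated splitting is not minimal. There, domination turns
a lack of expansion on one bundle into contraction on the other. Then
either Liao's selecting argument \cite{L,We} applies, or one bundle is
uniform and Ma\~n\'e's nested discs \cite{M1} select an orbit that avoids
a ball. We run this scheme on the orbits lying just outside $H$. The
selecting argument gives them one uniform bundle. A second one, which
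accessibility would require, is not available. Instead we use the nested
discs to select orbits that avoid a large family of small perturbations,
except at chosen times when they enter a chosen one. The perturbations
come from Millionshchikov's rotation method \cite{Mi}, and the selected
orbits have a dominated splitting into lines (Proposition \ref{steer}).
This leaves a problem with one center direction, which we treat with
center arcs in the spirit of Crovisier's central models \cite{C}.

\section{Lyapunov stability and uniform bundles}

We first list the standard results that will be used. A compact invariant
set is called {\it simple} if it has an invariant splitting into $d$ line
bundles $E_1,\dots,E_d$, each dominating the next. The singular values of
a linear map are denoted by $s_1\ge\dots\ge s_d$.

\begin{enumerate}
\item[(F1)] A dominated splitting is continuous and is determined by the
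dimensions of its bundles. It extends to the maximal invariant set of a
small neighborhood, also for nearby diffeomorphisms, and uniform bundles
remain uniform \cite[Appendix B]{BDV}. There is an {\it adapted} metric,
in which domination and uniform contraction or expansion hold with $C=1$
\cite{Go}. The bundles can be made orthogonal for a continuous adapted
metric, and nearly orthogonal for a smooth one.

\item[(F2)] Each bundle of a dominated splitting is tangent to a
continuous, locally invariant family of $C^1$ plaques
\cite[Theorem 5.5]{HPS}. Fix a continuous metric and $a>0$. If
$\prod_{k=0}^{n-1}\|Df|_{E(f^kx)}\|\le e^{-an}$ for all $n\ge1$, then a
disc of uniform radius in the $E$-plaque of $x$ lies in the stable set of
$x$ (see \cite{ABC,We}). The same holds for $F$ and $f^{-1}$.

\item[(F3)] A continuous invertible linear cocycle over a homeomorphism of
a compact space has a dominated splitting into lines if and only if there
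are $C\ge1$ and $\theta\in(0,1)$ such that every product $A$ of $n$
consecutive maps satisfies
\begin{equation}\label{gap}
s_{i+1}(A)\le C\theta^n s_i(A),\qquad 1\le i<d.
\end{equation}
If \eqref{gap} holds for all products of matrices from a compact subset of
$GL(d,\mathbb R)$, then it holds, with other constants, for a neighborhood
of this subset \cite{BG}.

\item[(F4)] For a generic $f$ all periodic orbits are hyperbolic, and every
ergodic measure $\mu$ is a weak$^*$ limit of periodic measures whose
supports converge to the support of $\mu$ in the Hausdorff distance
\cite{M2,ABC}.
\end{enumerate}

In this section $H$ is a bi-Lyapunov stable set of an arbitrary $f$. A
sequence of points or sets {\it approaches} $H$ if its terms are disjoint
from $H$ and every neighborhood of $H$ contains all but finitely many of
them. A sequence of measures approaches $H$ if the supports do.

\begin{lem}\label{basic}
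If $K$ is compact and disjoint from $H$, then the union of the orbits
meeting $K$ is at positive distance from $H$. If $(x_m)$ approaches $H$,
so do the orbit closures of the $x_m$. If two points are forward or
backward asymptotic, then both or neither belong to $H$.
\end{lem}

\begin{proof}
For the first assertion take $U=M\setminus K$ in the definition of
stability. The others follow from it and from the definition.
\end{proof}

The next proposition is the form that the selecting argument takes near
$H$. The way of producing a point that is hyperbolic for both bundles is
classical, see \cite{We,Wa}. What is special here is that points outside
$H$ can not accumulate on it with stable discs of uniform size.

\begin{pro}\label{select}
{\rm(1)} Let $\Lambda$ be a compact invariant set with a dominated
splitting $E\oplus F$, where we allow $F=0$. Fix a continuous adapted
metric and $a>0$. There is a neighborhood $V$ of $H$ such that $E$ is
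uniformly contracted on the closure of the union of the orbits of all
$x\in(\Lambda\cap V)\setminus H$ with
\begin{equation}\label{avg}
\limsup_{n\to\infty}\frac1n\sum_{k=0}^{n-1}\log\|Df|_{E(f^kx)}\|<-a.
\end{equation}
{\rm(2)} No hyperbolic set, even with one bundle equal to zero, contains a
sequence approaching $H$.
\end{pro}

\begin{proof}
(1) Decreasing $a$, we may assume
$\|Df|_{E(x)}\|\cdot\|Df^{-1}|_{F(fx)}\|\le e^{-2a}$ on $\Lambda$. For $x$
satisfying \eqref{avg} define $S:\mathbb Z\to\mathbb R$ by $S(0)=0$ and
$$S(k+1)-S(k)=\log\|Df|_{E(f^kx)}\|+a.$$
Call $t$ a {\it record} if $S(k)\le S(t)$ for all $k\ge t$. Since
$S(k)\to-\infty$ as $k\to+\infty$, there are arbitrarily large records.

We claim that there are $V$ and $N$ such that, when
$x\in V\setminus H$, every record $t$ is preceded by a record in
$[t-N,t)$. Suppose that $t$ is a record and $[t-N,t)$ contains none. Then
$S<S(t)$ on $[t-N,t)$, since otherwise a maximum point of $S$ on this
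interval would be a record. By domination, $y=f^tx$ satisfies
\begin{align*}
&\prod_{k=0}^{n-1}\|Df|_{E(f^ky)}\|\le e^{-an}\quad(n\ge1),\\
&\prod_{k=0}^{n-1}\|Df^{-1}|_{F(f^{-k}y)}\|\le e^{-an}\quad(1\le n\le N).
\end{align*}
If the claim fails we obtain such points $y_m\notin H$, with $N=m$,
converging to a point $y\in H\cap\Lambda$. The limit satisfies the second
inequality for all $n$. By (F2) the stable set of $y_m$ meets the unstable
set of $y$ for large $m$. (If $F=0$, it contains $y$.) This contradicts
Lemma \ref{basic}.

Thus every interval $[k-N,k]$ contains a record $t$. For $n\ge0$ we get
$S(k+n)\le S(t)\le S(k)+C$, with $C$ independent of $x$ and $k$. Hence
$\|Df^n|_{E(f^kx)}\|\le e^{C-an}$, and this passes to the closure.

(2) Such a sequence would have a subsequence $x_m\to x\in H$, and
$W^s_{loc}(x_m)$ would meet $W^u_{loc}(x)$, against Lemma \ref{basic}.
\end{proof}

Finally let $\Lambda$ have a dominated splitting
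$E^s\oplus E^c\oplus E^u$, with $E^s$ uniformly contracted (possibly
zero), $\dim E^c=1$ and $E^u$ uniformly expanded. Fix thin cone fields
around the three bundles near $\Lambda$. Embedded discs tangent to them
are called {\it $s$-discs}, {\it $c$-arcs} and {\it $u$-discs}. If $U$ is
a small neighborhood of $\Lambda$, every point $x$ whose forward orbit
stays in $U$ has a local strong stable manifold $W^s_{loc}(x)$. It is an
$s$-disc of uniform radius that depends continuously on $x$ \cite{HPS}.
The same holds for backward orbits and $W^u_{loc}(x)$.

\begin{lem}\label{cross}
If the cones are thin and $U$ is small, there is $c>0$ with the following
property for all $t\in(0,c]$. Let $\gamma\subset U$ be a $c$-arc that
extends a length $t$ on both sides of a point $x$. Let
$(D_w)_{w\in\gamma}$ be a continuous family of $u$-discs of radius $t$
centered at $w$. Then every $s$-disc $D$ of radius $t$ centered within
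distance $ct$ of $x$ meets some $D_w$. The same holds with $s$ and $u$
exchanged.
\end{lem}

\begin{proof}
Take a chart of bounded distortion centered at $x$ in which the axes of
the three cones at $x$ are the coordinate subspaces. There is a constant
$c_1>0$ such that, for small $c$, the following holds. The center of $D$
has norm at most $c_1t/10$. The arc $\gamma$, the disc $D$, and the discs
$D_w$ for which the center coordinate satisfies $|w^c|\le c_1t$, contain
graphs of $\frac1{100}$-Lipschitz maps over the balls of radius $2c_1t$ in
the corresponding subspaces. By the contraction principle there is a
unique pair of points $p(w)\in D_w$, $q(w)\in D$ on these graphs with the
same $s$- and $u$-coordinates, and it depends continuously on $w$. The
number $p(w)^c-q(w)^c$ differs from $w^c$ by less than $c_1t/2$. So it has
opposite signs at $w^c=\pm c_1t$, and vanishes for some $w$.
\end{proof}

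\section{unstable leaves and simple sets}

An {\it unstable lamination} is a compact invariant set $X$ with a
dominated splitting $E\oplus F$ such that $F$ is uniformly expanded and $X$
contains the strong unstable manifolds $W^{uu}(x)$, $x\in X$, tangent to
$F$. These are its {\it leaves}. We write $W^{uu}_\rho(x)$ for the closed
ball of radius $\rho$ in the leaf. This section does not involve $H$, and
is devoted to the following result.

\begin{pro}\label{steer}
For a generic $f$, every unstable lamination $X$ contains simple sets
$Z\subset Z'$ with the following properties.
\begin{enumerate}
\item $Z$ meets every nonempty compact invariant subset of $X$ that is a
union of leaves.
\item For every $\rho>0$ there is $\delta>0$ such that, if $x\in X$ and
$d(f^{-n}x,Z)\le\delta$ for all $n\ge0$, then there is
$y\in W^{uu}_\rho(x)\cap Z'$ with $\omega(y)\subset Z$.
\end{enumerate}
\end{pro}

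We need two lemmas of linear algebra. Let $A$ be an isomorphism between
$d$-dimensional Euclidean spaces and let
$\xi=(V_1\subset\dots\subset V_d)$ be a complete flag. Let $J_i$ be the
factor by which $A$ multiplies volume on $V_i$, put $J_0=1$, and define
$$G_i(A,\xi)=\frac{J_i^2}{J_{i-1}J_{i+1}},\qquad
G(A,\xi)=\min_{1\le i<d}G_i(A,\xi).$$
In orthonormal bases adapted to $\xi$ and $A\xi$ the map $A$ is upper
triangular, and $G_i=|A_{ii}/A_{i+1,i+1}|$. In particular
$G_i(BA,\xi)=G_i(B,A\xi)G_i(A,\xi)$.

The first lemma is a finite form of the rotation method of \cite{Mi}. Note
that its constants do not depend on $B$.

\begin{lem}\label{rotate}
Given $K\ge1$ and $\kappa\in(0,\frac12)$ there are $n_0\ge1$ and
$\delta_0>0$ with the following property. Let $A_0,\dots,A_{n_0-1},B$ be
composable isomorphisms with $\|A_k^{\pm1}\|\le K$, and let $\xi$ be a
flag. Then there are linear maps $P_k$ with $\|P_k-\Id\|\le\kappa$ such
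that
$$G(BA_{n_0-1}P'_{n_0-1}\cdots A_0P'_0,\xi)\ge4
\quad\text{whenever all }\|P'_k-P_k\|\le\delta_0.$$
\end{lem}

\begin{proof}
We first find $c_0>0$, depending only on $\kappa$ and $d$, such that for
every isomorphism $T$ and flag $\xi$ there is a rotation $R$ with
$\|R-\Id\|\le\kappa$ and
\begin{equation}\label{general}
G(T,\zeta)\ge c_0\quad\text{for all flags $\zeta$ with }
d(\zeta,R\xi)\le c_0.
\end{equation}
Let $\eta$ be the flag spanned by the right singular vectors of $T$, in
decreasing order. Let $\omega_i(\zeta)$ be a unit $i$-vector representing
the $i$-th space of $\zeta$, and put
$m(\zeta,\eta)=\min_i|\langle\omega_i(\zeta),\omega_i(\eta)\rangle|$. The
volume factors of $T$ on $\zeta$ satisfy
$$m(\zeta,\eta)\,s_1\cdots s_i\le J_i\le s_1\cdots s_i,$$
so $G(T,\zeta)\ge m(\zeta,\eta)^2$. The function $m$ is continuous, and for
each $\eta$ it is positive on a dense set of $\zeta$. By compactness
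$\max_Rm(R\xi,\eta)$ is bounded away from zero, and uniform continuity of
$m$ gives \eqref{general}.

Choose $\nu>1$ with $\nu^d\le1+\kappa$, and $n_0$ with
$\nu^{n_0-1}c_0\ge8$. Put $A=A_{n_0-1}\cdots A_0$. Let $P_0=R$ be given by
\eqref{general} for $T=BA$, and put $\zeta=R\xi$. For $k\ge1$ let $P_k$ be
$\mathrm{diag}(\nu^{d-1},\dots,\nu,1)$ in an orthonormal basis adapted to
$A_{k-1}\cdots A_0\zeta$. The product $A_{n_0-1}P_{n_0-1}\cdots A_0P_0$
sends $\xi$ to $A\zeta$, and its $G_i$ at $\xi$ equals
$\nu^{n_0-1}G_i(A,\zeta)$.

Let $A'$ be the product with $P'_k$ in place of $P_k$, and put
$\zeta'=A^{-1}A'\xi$. If $\delta_0$ is small in terms of $K$, $n_0$ and
$c_0$, then $d(\zeta',\zeta)\le c_0$ and
$G_i(A',\xi)\ge\frac12\nu^{n_0-1}G_i(A,\zeta')$. Therefore
$$G_i(BA',\xi)=G_i(B,A\zeta')G_i(A',\xi)
\ge\tfrac12\nu^{n_0-1}G_i(BA,\zeta')\ge4.$$
\end{proof}

\begin{lem}\label{flags}
Given $R\ge1$ there are $\eta>0$, $C\ge1$ and $\theta\in(0,1)$ with the
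following property. Let $A_1,\dots,A_n$ be composable isomorphisms with
$\|A_k^{\pm1}\|\le R$, and let $\xi_k$ be flags with $G(A_k,\xi_k)\ge2$ for
all $k$ and $d(A_k\xi_k,\xi_{k+1})\le\eta$ for $k<n$. Then
$A=A_n\cdots A_1$ satisfies \eqref{gap}.
\end{lem}

\begin{proof}
Let $\mathcal T$ be the compact set of upper triangular matrices $T$ with
$\|T^{\pm1}\|\le R$ and $|T_{ii}|\ge2|T_{i+1,i+1}|$. In orthonormal bases
adapted to $\xi_1,\dots,\xi_n,A_n\xi_n$, each $A_k$ is close to
$\mathcal T$ when $\eta$ is small. By (F3) it suffices to treat a product
$T$ of $n$ elements of $\mathcal T$.

Let $P$ and $S$ be its diagonal blocks of sizes $i$ and $d-i$. Expand the
entries of $S$ and of $P^{-1}$ as sums of products of entries of the
factors, or of their inverses. Each nonzero term contains fewer than $d$
off-diagonal entries, and there are $O(n^d)$ such terms. Hence
$$\|S\|\le C'n^d|T_{i+1,i+1}|,\qquad \|P^{-1}\|\le C'n^d/|T_{ii}|.$$
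Since $s_{i+1}(T)\le\|S\|$ and $s_i(T)\ge\|P^{-1}\|^{-1}$, the ratio
$s_{i+1}(T)/s_i(T)$ is $O(n^{2d}2^{-n})$.
\end{proof}

\noindent{\it Proof of Proposition \ref{steer}.} Take a countable family of
compact sets $\mathcal N$ that contains a basis of neighborhoods of every
compact subset of $M$. For $1\le u<d$ let $\mathcal U(\mathcal N,u)$ be the
open set of diffeomorphisms whose maximal invariant set in $\mathcal N$ is
empty, or has a dominated splitting with $F$ uniformly expanded and
$\dim F=u$. Fix $f\in\mathcal U(\mathcal N,u)$ and an open neighborhood
$\mathcal V\subset\mathcal U(\mathcal N,u)$ of $f$. We will find a nonempty
open set of $h\in\mathcal V$ for which the conclusion holds for all
unstable laminations $X\subset\mathcal N$ with $u$-dimensional leaves.

This is enough. Indeed the union of these open sets with the complement of
$\overline{\mathcal U(\mathcal N,u)}$ is open and dense, and we intersect
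over all $(\mathcal N,u)$. If a map in the intersection has an unstable
lamination $X$, then by (F1) it belongs to $\mathcal U(\mathcal N,u)$ for
some $\mathcal N\supset X$.

\medskip

{\it Step 1. The constants.} Let $\Lambda$ be the maximal invariant set of
$f$ in $\mathcal N$, which we may assume nonempty. Choose a smooth metric
and $\lambda<1$ such that on $\Lambda$
$$\|Df^{-1}|_F\|<\lambda,\qquad
\|Df|_{E(x)}\|\cdot\|Df^{-1}|_{F(fx)}\|<\lambda,$$
and $E$, $F$ are nearly orthogonal. Extend $E$ and $F$ continuously to a
neighborhood of $\Lambda$, so that the components of any vector satisfy
$|v_E|,|v_F|\le2|v|$. Shrink $\mathcal V$ and choose $K\ge10$ so that the
following hold for $h\in\mathcal V$: $\|Dh^{\pm1}\|\le K$, and the leaves
of any $X$ as above are tangent to the cone $|v_E|\le|v_F|/2$ and are
expanded by $h$ by a factor at least $\lambda^{-1}$.

Fix a smooth function $\varphi:[0,\infty)\to[0,1]$ that equals $1$ on
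$[0,\frac12]$ and $0$ on $[1,\infty)$. For a linear map $P$ of $T_zM$, the
{\it bump} of radius $r$ at $z$ is the map
$v\mapsto v+\varphi(|v|/r)(Pv-v)$ in the exponential chart. Choose
$\kappa\in(0,\frac12)$ such that, for small $r$, precomposing $f$ with any
family of bumps with disjoint supports and $\|P-\Id\|\le\kappa$ gives an
element of $\mathcal V$.

Let $n_0$ and $\delta_0$ be given by Lemma \ref{rotate}, and put
$\sigma=K^{-n_0}/10$. By compactness there is a finite set $\mathcal P$ of
continuous fields of linear maps $P(x):T_xM\to T_xM$ with
$\|P-\Id\|\le\kappa$ whose values at each point are $\delta_0$-dense among
such maps. A {\it label} is an element
$w=(P_0,\dots,P_{n_0-1})\in\mathcal P^{n_0}$. Let $q$ be the number of
labels.

Three more constants will be chosen, in this order: a large integer
$N_0>n_0$, a large integer $L$, and a small $r>0$. Put
$$T=L-n_0,\qquad D=L^2.$$
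For $z\in M$ and a label $w$ define $\Phi(z,w):T_zM\to T_{f^Lz}M$ by
$$\Phi(z,w)=Df^T(f^{n_0}z)\circ(Df\cdot P_{n_0-1})(f^{n_0-1}z)
\circ\dots\circ(Df\cdot P_0)(z).$$
By Lemma \ref{rotate}, whatever the value of $L$,
\begin{equation}\label{label}
\text{for each flag $\xi$ at $z$ some label $w$ has }
G(\Phi(z,w),\xi)\ge4.
\end{equation}

The symbols $O(\cdot)$ and $o(\cdot)$ refer to $r\to0$ with all other
constants fixed, and are uniform in the points involved. For points at
distance $O(r)$ we write $y-x=\exp_x^{-1}y$ and $x+v=\exp_xv$, and we
identify tangent spaces by parallel transport. The rules of vector
addition then hold up to $o(r)$, and $f^ty-f^tx=Df^t(x)(y-x)+o(r)$ for
bounded $t$.

Choose $\epsilon(r)\to0$ with $\epsilon(r)/r\to\infty$ such that, if the
$C^0$ distance from $h$ to $f$ is at most $3Kr$, then the maximal invariant
set of $h$ in $\mathcal N$ lies within $\epsilon(r)$ of $\Lambda$. All
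points below are at distance $o(1)$ from $\Lambda$. So at these points $Df$
preserves $E\oplus F$ up to $o(1)$, and its diagonal blocks satisfy the two
inequalities above.

\medskip

{\it Step 2. The perturbation.} Consider the boxes
$$Q(x,a)=\{y:\ |(y-x)_E|\le ar,\ |(y-x)_F|\le aDr\}.$$
Let $\Sigma$ be a set of labelled points, called {\it sites}, within
$3\epsilon(r)$ of $\Lambda$, which is maximal with the following two
properties.
\begin{enumerate}
\item[(S1)] The points $f^kz$, for distinct pairs $(k,z)$ with
$|k|\le N_0$ and $z\in\Sigma$, are at distance at least $100K^{N_0}r$ from
each other.
\item[(S2)] If $z\ne z'$ have the same label, then
$z'\notin Q(z,\sigma/20)$.
\end{enumerate}
It exists and is finite by (S1). Put
$\Sigma^*=\{f^iz:z\in\Sigma,\ 0\le i<n_0\}$.

After dividing $F$-coordinates by $D$, the sites of one label in $Q(x,a)$
are $\sigma r/25$-separated in the norm $\max(|v_E|,|v_F|)$. So for fixed
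$a\ge1$ and small $r$,
\begin{equation}\label{pack}
\#(\Sigma\cap Q(x,a))\le q(60a/\sigma)^d.
\end{equation}
As $f^{-i}Q(x,10)\subset Q(f^{-i}x,20K^{n_0})$ for $0\le i<n_0$, it follows
that
\begin{equation}\label{sparse}
\#(\Sigma^*\cap Q(x,10))\le C_1,
\end{equation}
where $C_1$ depends neither on $N_0$ nor on $L$. On the other hand, for
large $L$ the sites have the following density property.
\begin{enumerate}
\item[(S3)] For every $x$ within $2\epsilon(r)$ of $\Lambda$ and every label
$w$ there is a site $z$ with label $w$ such that $|(z-x)_E|\le\sigma r/10$
and $|(z-x)_F|\le Dr$.
\end{enumerate}

Suppose not. Take a unit vector $v\in F(x)$ and consider the points
$z=x+sv$ with $|s|\le Dr/2$. Adding any one of them to $\Sigma$ with label
$w$ preserves (S2), so it must violate (S1). This can happen in two ways.

The first is that $d(f^kz,f^{k'}z')<100K^{N_0}r$ for some $z'\in\Sigma$ and
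$|k|,|k'|\le N_0$. Then $z'\in Q(f^{k-k'}x,300K^{2N_0})$. By \eqref{pack}
the number of such triples $(k,k',z')$ is bounded independently of $L$.
Each triple confines $z$ to a ball of radius $100K^{2N_0}r$.

The second is that $d(f^kz,f^{k'}z)<100K^{N_0}r$ for some
$-N_0\le k<k'\le N_0$. Let $z$ and $\tilde z$ both satisfy this. Their
difference is along $F$, so
$$\lambda^{-1}d(f^kz,f^k\tilde z)-o(r)\le d(f^{k'}z,f^{k'}\tilde z)
\le d(f^kz,f^k\tilde z)+200K^{N_0}r.$$
Hence $d(z,\tilde z)/r$ is bounded independently of $L$.

Altogether the parameters $s$ that violate (S1) have measure at most $C'r$,
with $C'$ independent of $L$. This is absurd if $D>C'$, and (S3) is proved.

For each site $z$ with label $w=(P_i)$ and each $0\le i<n_0$, take the bump
of radius $r$ at $f^iz$ with linear part $P_i(f^iz)$. By (S1) the supports
are disjoint. Let $g\in\mathcal V$ be $f$ precomposed with all these bumps,
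and write $\Phi(z)=\Phi(z,w)$.

From now on $h\in\mathcal V$ is any diffeomorphism at $C^1$ distance less
than $r^2$ from $g$, and $X\subset\mathcal N$ is an unstable lamination of
$h$ with $u$-dimensional leaves. For $x\in X$ put
$\Delta(x)=W^{uu}_{\sigma r/2}(x)$.

\medskip

{\it Step 3. Reaching a prescribed label.} Call $x$ {\it free} if
$d(x,f^kz)\ge10K^{N_0}r$ for all $z\in\Sigma$ and $-N_0<k<n_0$.

\medskip

\noindent{\bf Claim.} {\it Let $x\in X$ be free and let $w$ be a label. There
are a site $z'$ with label $w$ and a point $x'\in X$ such that
$d(x',z')\le\sigma r/2$, $h^{-T}\Delta(x')\subset\Delta(x)$, and
$$d(h^ty,\Sigma^*)\ge3r/2\quad\text{for all }y\in h^{-T}\Delta(x'),\
0\le t<T.$$}

By the cone condition, $W^{uu}_{\sigma r/4}(x)$ contains the points
$p(v)=x+v+\psi(v)$ with $v\in F(x)$ and $|v|\le\sigma r/10$, where $\psi$ is
a $1$-Lipschitz map to $E(x)$ and $\psi(0)=0$. Put $p_t(v)=f^t(p(v))$. Let
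$A_t$ be the product of the $F$-blocks of $Df$ along $x,\dots,f^{t-1}x$. For
$0\le s\le t\le T$ we have $\|A_sA_t^{-1}\|\le\lambda^{t-s}$, and by
domination
\begin{equation}\label{flat}
\begin{split}
(p_t(v')-p_t(v))_F&=A_t(v'-v)+o(r),\\
|(p_t(v')-p_t(v))_E|&\le\lambda^t|A_t(v'-v)|+o(r).
\end{split}
\end{equation}
We take $L$ so large that $\lambda^TD\le\sigma/40$.

Say that $v'$ is {\it hit} at time $t$ if $d(p_t(v'),\Sigma^*)\le2r$. Let
$S\subset F(x)$ be a segment of length $\sigma r/20$ starting at $0$. Say
that $v\in S$ is {\it bad} at time $t$ if some $v'$ with
$|A_T(v'-v)|\le2Dr$ is hit at time $t$. All such $v'$ satisfy
$|v'|\le\sigma r/10$.

We bound the proportion of $S$ that is bad at time $t$. Put
$$\ell=\min\{D,\sigma\lambda^{-t}/20\},\qquad e=2\lambda^{T-t}D.$$
Then $e\le2\ell$, and $|A_t(v'-v)|\le er$ for $v,v'$ as above. The segment
$A_tS$ has length at least $\ell r$. Cut it into pieces with lengths in
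$[\ell r,2\ell r]$, and fix a point $A_tv_0$ in one piece. If $A_tv$ lies in
this piece, then $|A_t(v'-v_0)|\le4\ell r$. By \eqref{flat}, a point of
$\Sigma^*$ that makes $v$ bad lies in $Q(p_t(v_0),10)$. By \eqref{sparse}
there are at most $C_1$ such points. If one of them makes both $v_1$ and
$v_2$ bad, then \eqref{flat} gives $|A_t(v_1-v_2)|\le(2e+9)r$. Since $A_t$
preserves proportions on $S$, the bad proportion is at most
$$C_1\frac{2e+9}{\ell}\le
C_1(4\lambda^{T-t}D+9)\Big(\frac1D+\frac{20\lambda^t}{\sigma}\Big).$$
The sum of these bounds over $N_0\le t\le T-N_0$ is at most
$$C_2\Big(\lambda^{N_0}+\frac LD+LD\lambda^T\Big),\qquad
C_2=\frac{200\,C_1}{\sigma(1-\lambda)}.$$
We choose $N_0$ with $C_2\lambda^{N_0}<1/2$. Then we choose $L$ so large that
this sum is less than $1$ and the earlier requirements on $L$ are met. Thus
some $v\in S$ is not bad at any time in $[N_0,T-N_0]$.

The point $p_T(v)$ is at distance $O(r)$ from $h^Tx\in X$. So (S3) applies to
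it and gives a site $z'$ with label $w$. Define $v'$ by
$A_T(v'-v)=(z'-p_T(v))_F$, the component being taken at $f^Tx$. Then
$|A_T(v'-v)|\le2Dr$, and by \eqref{flat}
$$d(p_T(v'),z')\le\sigma r/10+2\lambda^TDr+o(r)\le\sigma r/4.$$
By the choice of $v$, the parameter $v'$ is not hit at any time in
$[N_0,T-N_0]$. It is not hit at a time $0\le t<N_0$, because $x$ is free. It
is not hit at a time $T-N_0<t<T$ either: then $p_t(v')$ is within $K^{N_0}r$
of $f^{t-T}z'$, which by (S1) is at distance at least $100K^{N_0}r$ from
$\Sigma^*$.

Hence the orbits of $p(v')$ under $f$ and $g$ agree up to time $T$, and its
orbit under $h$ is within $O(r^2)$ of them. Put $x'=h^Tp(v')$. For
$0\le t\le T$ the set $h^{t-T}\Delta(x')$ is within leaf distance
$\lambda^{T-t}\sigma r/2$ of $h^tp(v')$. As
$p(v')\in W^{uu}_{\sigma r/4}(x)$, the claim follows.

\medskip

{\it Step 4. Nested discs.} Let $z$ be a site and let $d(y,z)\le3\sigma r$.
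We have $g^iz=f^iz$ for $0\le i\le n_0$, so the choice of $\sigma$ gives
$d(h^iy,f^iz)<r/2$ for these $i$. Thus the orbit of $y$ passes through the
linear parts of the bumps attached to $z$, and by (S1) the point $h^{n_0}y$
is free.

Let $I\subset\mathbb Z$ be an interval, and for $k\in I$ let $z_k$ be a site
and $\xi_k$ a flag at $z_k$. We say that $y\in X$ is {\it guided} over $I$ by
these data if for all $k\in I$:
\begin{enumerate}
\item[(G1)] $d(h^{kL}y,z_k)\le\sigma r$, and $d(h^{kL+t}y,\Sigma^*)\ge3r/2$
for $n_0\le t<L$;
\item[(G2)] $G(\Phi(z_k),\xi_k)\ge3$, and if $k+1\in I$ then $\xi_{k+1}$ is
the parallel transport of $\Phi(z_k)\xi_k$ from $f^Lz_k$ to $z_{k+1}$.
\end{enumerate}
Note that (G1) implies $d(f^Lz_k,z_{k+1})=O(r)$. We say {\it loosely guided}
if this holds with $3\sigma r$ and $5r/4$ in place of $\sigma r$ and $3r/2$.

For a loosely guided point, $Dh^L(h^{kL}y)=\Phi(z_k)+o(1)$. So for small $r$,
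Lemma \ref{flags} with $R=K^L$ applies to these derivatives. We obtain
constants $C,\theta$ such that \eqref{gap} holds for the derivative of $h$
along every subsegment, of any length $n$, of a loosely guided piece of
orbit.

Guided orbits can be continued, in the following sense.
\begin{enumerate}
\item[$(*)$] Let $x\in X$, $d(x,z_0)\le2\sigma r$ and
$G(\Phi(z_0),\xi_0)\ge3$. Then some $y\in\Delta(x)$ is loosely guided over
$k\ge0$, and guided over $k\ge1$, by data starting with $(z_0,\xi_0)$.
\end{enumerate}
Indeed, choose a label $w$ by applying \eqref{label} to the flag
$\Phi(z_0)\xi_0$ at $f^Lz_0$. The Claim, applied to the free point
$h^{n_0}x$, gives a site $z_1$ with label $w$ and a point $x_1$ such that
$d(x_1,z_1)\le\sigma r/2$ and $h^{-L}\Delta(x_1)\subset\Delta(x)$. Since
$d(z_1,f^Lz_0)=O(r)$, the transported flag $\xi_1$ satisfies
$G(\Phi(z_1),\xi_1)\ge3$. Repeating this we get nested compact sets
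$h^{-kL}\Delta(x_k)$, and a point $y$ of their intersection satisfies $(*)$.

\medskip

{\it Step 5. The sets $Z$ and $Z'$.} Now $r$ is fixed. Let $Z_0$ be the set
of points of $X$ that are guided over $\mathbb Z$. It is $h^L$-invariant. It
is compact, because $\Sigma$ is finite and (G1), (G2) are closed conditions.
Put $Z=\bigcup_{0\le i<L}h^iZ_0$. For the same reason $\omega(y)\subset Z$
whenever $y$ is guided over $k\ge1$.

Let $Z_1\supset Z$ be the set of points of $X$ all of whose orbit segments
satisfy \eqref{gap} with the constants of Step 4. It is compact and
invariant, and it is simple by (F3). Let $U$ be a compact neighborhood of
$Z_1$ whose maximal invariant set is simple, and let $Z'$ be the intersection
of that set with $X$. By compactness there is $T_0$ such that a point
$y\in X$ lies in $U$ as soon as all subsegments of
$h^{-T_0}y,\dots,h^{T_0}y$ satisfy \eqref{gap}.

Let us prove (1). The closed balls of radius $10K^{N_0}r$ about the points in
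(S1) are pairwise disjoint. A leaf is connected and, by the cone condition,
is not contained in one of them. So every leaf contains a free point $x$.
Choose a label by applying \eqref{label} to any flag at $f^Tx$. The Claim,
followed by $(*)$, gives a point $y$ in the leaf of $h^Tx$ with
$\omega(y)\subset Z$. This proves (1).

For (2) we may assume that $U$ contains the $2\rho$-neighborhood of $Z$. Fix
$n_1>T_0+L$ with $\lambda^{n_1-T_0-L}r\le\rho$. Choose $\delta\le\rho$ such
that points at distance at most $\delta$ remain within
$\min(\rho,\sigma r/2)$ of each other for $n_1+L$ iterates.

Let $x$ be as in (2), and take $p\in Z$ with $d(x,p)\le\delta$. Choose
$n\in[n_1,n_1+L)$ with $h^np\in Z_0$, and let $(z_k,\xi_k)$ guide $h^np$.
Apply $(*)$ to $h^nx$ and $(z_0,\xi_0)$, and write the resulting point as
$h^ny$. Then $\omega(y)\subset Z$. For $t\le n$ the leaf distance from $h^ty$
to $h^tx$ is at most $\lambda^{n-t}\sigma r/2$. Therefore
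$y\in W^{uu}_\rho(x)$, and $h^ty\in U$ for all $t\le T_0+L$.

Moreover $d(h^ty,h^tp)\le\sigma r$ for $0\le t\le n$. So $h^ny$ is loosely
guided over $\{k:n+kL\ge0\}$, by the data of $h^np$ for $k\le0$ and by the
new data for $k\ge0$. Hence $h^ty\in U$ for all $t\ge T_0+L$ as well, and
$y\in Z'$. \qed

\section{dominated splitting and bi-Lyapunov stability}

We now apply the results of the last two sections to the orbits just
outside $H$.

\vskip.4cm

\noindent{\it Proof of Main Theorem.} Let $f$ and $f^{-1}$ satisfy (F4) and
Proposition \ref{steer}. Suppose that $H\ne M$ is nonempty and bi-Lyapunov
stable, with a dominated splitting $E\oplus F$. We pass to subsequences, and
discard finitely many terms, without changing notation.

\medskip

{\it Step 1. An unstable lamination.} The maximal invariant set $O$ of a
small compact neighborhood of $H$ is itself a neighborhood of $H$, and the
splitting extends to $O$. In an adapted metric put
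$$\alpha(x)=\log\|Df|_{E(x)}\|,\qquad\beta(x)=\log\|Df^{-1}|_{F(x)}\|,$$
so that $\alpha+\beta\circ f\le-4b$ on $O$ for some $b>0$.

Since $M$ is connected, $H$ is not open. By Lemma \ref{basic} there is a
sequence of ergodic measures approaching $H$. Each of them has
$\int\alpha\le-2b$ or $\int\beta\le-2b$. Replacing $f$ by $f^{-1}$ if
necessary, we may assume that all of them satisfy the second inequality.

For small $\epsilon>0$ let $X_0$ be the invariant set of points $x\notin H$
such that
$$\limsup_{n\to\infty}d(f^{-n}x,H)<\epsilon,\qquad
\limsup_{n\to\infty}\frac1n\sum_{k=0}^{n-1}\beta(f^{-k}x)<-b.$$
The first condition keeps the whole orbit of $x$ in a small neighborhood of
$H$, contained in $O$. The set $X_0$ contains a sequence approaching $H$. By
Proposition \ref{select}(1) for $f^{-1}$, the bundle $F$ is uniformly expanded
on $X=\overline{X_0}$. A point that is backward asymptotic to a point of $X_0$
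belongs to $X_0$. By continuity of local leaves, $X$ is an unstable
lamination.

Every sequence of ergodic measures $\mu_m$ on $X$ that approaches $H$
satisfies
\begin{equation}\label{margin}
\int\beta\,d\mu_m\le-2b\quad\text{for large }m.
\end{equation}
Otherwise $\int\alpha\,d\mu_m<-2b$ along a subsequence. By Proposition
\ref{select}(1) the closure of the union of the supports would be hyperbolic,
against Proposition \ref{select}(2).

\medskip

{\it Step 2. A one-dimensional center.} Let $Z\subset Z'\subset X$ be given by
Proposition \ref{steer}, with line bundles $E_1,\dots,E_d$. On $Z'$ take a
continuous metric that makes them orthogonal and satisfies
$\|Df|_{E_{i+1}}\|\le e^{-b'}\|Df|_{E_i}\|$ for some $b'>0$. Then
\begin{align*}
\|Df|_{E_i\oplus\dots\oplus E_d}\|&=\|Df|_{E_i}\|,\\
\|Df^{-1}|_{E_1\oplus\dots\oplus E_i}\|&=\|Df^{-1}|_{E_i}\|.
\end{align*}
For an ergodic measure $\mu$ on $Z$ let $\chi_i(\mu)$ be its exponent along
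$E_i$, so that $\chi_{i+1}\le\chi_i-b'$.

Take a sequence in $X_0$ that approaches $H$. For each term consider the
closure of the union of the leaves through its orbit. By Lemma \ref{basic}
these sets approach $H$, and by Proposition \ref{steer}(1) they meet $Z$. So
$Z$ carries a sequence of ergodic measures approaching $H$.

Let $j$ be the largest index for which there is such a sequence $(\mu_m)$ with
$\inf_m\chi_j(\mu_m)>0$, and fix this sequence. We have $j\ge\dim F$, since
$F$ is uniformly expanded on $Z$. Let $\Lambda\subset Z$ be the closure of the
union of the supports of the $\mu_m$. By Proposition \ref{select} for $f^{-1}$,
the bundle $E^u=E_1\oplus\dots\oplus E_j$ is uniformly expanded on $\Lambda$,
and $j<d$. By the maximality of $j$, every sequence $(\nu_m)$ of ergodic
measures on $Z$ that approaches $H$ satisfies
\begin{equation}\label{max}
\limsup_{m\to\infty}\chi_{j+1}(\nu_m)\le0.
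\end{equation}
Put $E^c=E_{j+1}$ and $E^s=E_{j+2}\oplus\dots\oplus E_d$. If $E^s\ne0$, then
$\chi_{j+2}(\mu_m)<-b'/2$ for large $m$, and $E^s$ is uniformly contracted on
$\Lambda$ by Proposition \ref{select}(1). If $E^s=0$, the $s$-discs below are
points.

From now on lengths are measured in a smooth metric that is close, on $Z'$, to
the one above. Take cones, a compact neighborhood $U$ of $\Lambda$ and a
constant $c$ as in Lemma \ref{cross}, with $c$ smaller than the radius of the
local strong manifolds. We may assume that the splitting
$E^s\oplus E^c\oplus E^u$ extends to the maximal invariant set of $U$, with
center plaques $W^c(x)$, and that on $Z'\cap U$ the bundle $E^s$ lies in the
interior of the $s$-cone.

We have $F\subset E^u$ on $\Lambda$. So, the cones being thin and $U$ small,
there are $\rho_0>0$ and $\theta<1$ such that $U$ contains the
$3\rho_0$-neighborhood of $\Lambda$ and
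\begin{equation}\label{ratio}
|Df^{-1}v|\le\theta\,|Df^{-1}v'|
\end{equation}
for all unit vectors $v\in F(x)$, $x\in X\cap U$, and $v'$ in the $c$-cone at a
point $x'\in U$ with $d(x,x')\le2\rho_0$. Choose $\rho>0$ such that all
backward iterates of the discs $W^{uu}_\rho(x)$, $x\in X$, have diameter at
most $\rho_0$. Finally choose $\delta\in(0,\min(\rho_0,c))$ such that:
\begin{itemize}
\item Proposition \ref{steer}(2) holds with $\rho$ and $2\delta$;
\item $|\beta(x)-\beta(x')|<b/2$ for $x,x'\in O$ with $d(x,x')\le\delta$;
\item both halves of each $W^c(x)$ are longer than $\delta$, and the part of
$W^c(x)$ within length $\delta$ of $x$ is a $c$-arc that $f$ maps into
$W^c(fx)$.
\end{itemize}

\medskip

{\it Step 3. Periodic center arcs.} By (F4) and \eqref{margin} there are
periodic orbits $P_m$ that approach $H$, lie within $1/m$ of $\Lambda$, and on
which the average of $\beta$ is less than $-3b/2$. Take $p_m\in P_m$
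converging to a point $p\in\Lambda\cap H$. Let $\tau_m$ be twice the period, so
that $Df^{\tau_m}$ preserves the orientation of $E^c(p_m)$.

Consider closed arcs $A\subset W^c(p_m)$ with an endpoint at $p_m$. Call $A$ a
{\it forward arc} if $f^{\tau_m}A\subset A$ and, for all $k\ge0$, the arc
$f^kA$ lies in $W^c(f^kp_m)$ and has length at most $\delta$. Define {\it
backward arcs} in the same way with $f^{-1}$. The points of a forward arc have
their forward orbits in $U$, and so have local strong stable manifolds. The
points of a backward arc have local strong unstable manifolds.

{\it Forward and backward arcs are disjoint from $H$.} Indeed, on a forward arc
$f^{\tau_m}$ is an increasing map of an interval. It has finitely many fixed
points by (F4). Two consecutive ones are the backward and forward limits of one
orbit, so by Lemma \ref{basic} both or neither lie in $H$. As $p_m\notin H$,
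none of them lies in $H$. Every point of the arc converges to a fixed point, so
it is not in $H$ either. Backward arcs are treated in the same way.

{\it Each half of $W^c(p_m)$ contains a forward or a backward arc whose length
is bounded below independently of $m$.} To see this, choose a half for each
$m$. Let $I_m$ be the longest arc in it that starts at $p_m$ and satisfies
$|f^kI_m|\le\delta$ for $0\le k\le\tau_m$. The arcs $I_m$ and $f^{\tau_m}I_m$
lie in the same half, so one contains the other. Let $A_m$ be the larger one.
It is a forward arc if $A_m=I_m$, and a backward arc if $A_m=f^{\tau_m}I_m$.

Suppose that $|A_m|\to0$ along a subsequence. By the maximality of $I_m$, some
arc $B_m=f^{k_m}I_m$ with $0\le k_m\le\tau_m$ has length $\delta$. Both $k_m$
and $\tau_m-k_m$ tend to infinity. So a limit $z$ of the midpoints of the $B_m$
has its whole orbit within $\delta$ of $\Lambda$, and both $W^s_{loc}(z)$ and
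$W^u_{loc}(z)$ are defined. The arcs $I_m$ approach $H$, so $z\in H$ by
stability.

If $A_m$ is a forward arc, then $B_m$ is a forward iterate of it. For large
$m$, Lemma \ref{cross} shows that $W^u_{loc}(z)$ meets $W^s_{loc}(w)$ for some
$w\in B_m$. If $A_m$ is a backward arc, then $B_m$ is a backward iterate of it,
and $W^s_{loc}(z)$ meets $W^u_{loc}(w)$ for some $w\in B_m$. Since $w\notin H$,
both conclusions contradict Lemma \ref{basic}. This proves the lower bound.

\medskip

{\it Step 4. The contradiction.} There are two possibilities.

\medskip

Subcase 1. Along a subsequence, the two halves of $W^c(p_m)$ contain arcs of
the same kind with lengths bounded below. Their union is a $c$-arc $\gamma_m$,
disjoint from $H$, that extends a fixed length on both sides of $p_m$. If the
arcs are forward, Lemma \ref{cross} shows that $W^u_{loc}(p)$ meets
$W^s_{loc}(w)$ for some $w\in\gamma_m$ when $m$ is large. This contradicts
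Lemma \ref{basic}, because $p\in H$. The backward case is symmetric.

\medskip

Subcase 2. There is no such subsequence. Then for some $t>0$ and all large $m$,
one half contains a forward arc and the other a backward arc $A_m$, both of
length at least $2t$. The set
$$J_m=\bigcap_{k\ge0}f^{-k\tau_m}A_m$$
is $f^{\tau_m}$-invariant, so it is the point $p_m$ or a forward arc. As we are
not in Subcase 1, $|J_m|\to0$.

Let $x_m\in A_m$ be at length $t$ from $p_m$. Its backward orbit accumulates on
$J_m$, so $(x_m)$ approaches $H$. This backward orbit also stays within
$\delta$ of that of $p_m$. By the choice of $\delta$ and of $P_m$, for large
$m$ we have $x_m\in X_0$ and $d(f^{-n}x_m,Z)\le2\delta$ for all $n\ge0$.
Proposition \ref{steer}(2) gives points
$$y_m\in W^{uu}_\rho(x_m)\cap Z'\quad\text{with}\quad\omega(y_m)\subset Z.$$
By Lemma \ref{basic} the points $y_m$ and the sets $\omega(y_m)$ approach $H$.
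We may assume that $y_m\to y\in H$.

Suppose that $E^s\ne0$. By \eqref{max}, for large $m$ every ergodic measure on
$\omega(y_m)$ has $\chi_{j+2}\le-2b'/3$. So $y_m$ satisfies \eqref{avg} for the
bundle $E^s$ of $Z'$, with $a=b'/2$. By Proposition \ref{select}(1), $E^s$ is
uniformly contracted on the closure of the union of the orbits of the $y_m$.
This closure contains the points $f^{-k}y$, $k\ge0$, which lie in $U$. So there
is $t_1\in(0,c]$ such that each of them has a local strong stable manifold
$D_k$ which is an $s$-disc of radius $t_1$. By Lemma \ref{basic},
$D_k\subset H$. If $E^s=0$ we put $D_k=\{f^{-k}y\}$ and $t_1=c$.

Let $l_{k,m}$ be the length of the shorter of the two parts into which
$f^{-k}x_m$ divides $f^{-k}A_m$, and put $t_{k,m}=\min(l_{k,m},t_1)$. Join
$x_m$ to $y_m$ by a path of length at most $\rho$ in their leaf, and compare
its backward iterates with those of $A_m$. By \eqref{ratio},
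$$d(f^{-k}x_m,f^{-k}y_m)\le\theta^k\,\frac\rho t\,l_{k,m}.$$
The left side also tends to zero as $k\to\infty$, uniformly in $m$, since $F$
is uniformly expanded on $X$. So we can fix $k$ such that it is at most
$c\,t_{k,m}/2$ for all $m$.

For this $k$ the numbers $t_{k,m}$ are bounded below, and
$f^{-k}y_m\to f^{-k}y$. Hence $d(f^{-k}x_m,f^{-k}y)\le c\,t_{k,m}$ for large
$m$. By Lemma \ref{cross}, the disc $D_k\subset H$ meets $W^u_{loc}(w)$ for some
$w\in f^{-k}A_m$. Since $w\notin H$, this contradicts Lemma \ref{basic}.

\medskip

Neither subcase can occur, and therefore $H=M$. \qed

\vskip.4cm

\noindent{\it Proof of Corollary \ref{cor}.} For a generic $f$, every
bi-Lyapunov stable homoclinic class has a dominated splitting
\cite[Theorem 1.1]{P}. So (1) follows from the Main Theorem.

For a generic $f$, the periodic points are dense in the chain recurrent set,
and every chain recurrence class with a periodic point is a homoclinic class
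\cite{BC}. Moreover, every homoclinic class with nonempty interior is
bi-Lyapunov stable \cite{ABD}. Suppose that the nonwandering set contains an
open ball. The ball is connected, so it lies in one chain recurrence class.
This class is then a bi-Lyapunov stable homoclinic class, and it equals $M$ by
(1). Homoclinic classes are transitive, which gives (2).

A bi-Lyapunov stable aperiodic class with a dominated splitting would be equal
to $M$. But a generic $f$ has a periodic point, and (3) follows. \qed

\begin{remark}
None of the hypotheses of the Main Theorem can be dropped. The Cantor sets of
\cite{BD} show that domination is needed. A Plykin attractor persists under
perturbation, and shows that stability in one direction of time is not enough.
For genericity, let $f_A$ be an Anosov automorphism of $\mathbb T^2$ and
consider $f_A\times\Id$ on $\mathbb T^2\times\mathbb T$. For every nonempty
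proper closed set $K\subset\mathbb T$, the set $\mathbb T^2\times K$ is
bi-Lyapunov stable and has a dominated splitting.
\end{remark}

\end{document}
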